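\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\ext}{\mathrm{ex}}
\newcommand{\cod}{\operatorname{cod}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\e}{\epsilon}

\title{On the extremal number of hypercubes and\\ unbalanced incidence graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Extending work of Janzer and Sudakov, Baek, Conlon and Lee bounded the extremal number of every generalised face-incidence graph. For the hypercube $Q_d$, their exponent has the form $2-(1+o(1))/d$, as does the classical exponent of F\"uredi. We improve the leading constant, showing that $\ext(n,Q_d)=O(n^{2-11/(10d)})$ for all $d\ge 500$. We also prove a conjecture of Conlon and Lee for a family of reflection graphs whose parts may be arbitrarily unbalanced, including all $C_4$-free reflection graphs. Both proofs combine percolation arguments with an entropy inequality for $H$-free graphs.
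\end{abstract}

\section{Introduction}

A standard way to find a bipartite graph $H$ inside a graph $G$ is to show that there are many homomorphisms from $H$ to $G$ and then that some of them are injective. The second step is usually the harder one. Its most basic obstacle comes from stars, that is, homomorphisms sending one side of $H$ to a single vertex. Below a certain density, these outnumber the genuine copies of $H$ even when $G$ is random. This paper gives two ways of working below that density.

Write $\ext(n,H)$ for the maximum number of edges in an $H$-free graph on $n$ vertices. A theorem of F\"uredi~\cite{Fu91}, reproved with dependent random choice by Alon, Krivelevich and Sudakov~\cite{AKS03}, gives $\ext(n,H)=O(n^{2-1/r})$ whenever all degrees on one side of the bipartite graph $H$ are at most $r$. Conlon and Lee~\cite{CL21} proposed that this can be improved unless $H$ contains $K_{r,r}$.

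\begin{conjecture}\label{conj:CL}
Let $r\ge2$ and let $H$ be a bipartite graph with no $K_{r,r}$ whose degrees on one side are at most $r$. Then $\ext(n,H)=O(n^{2-1/r-c})$ for some $c>0$.
\end{conjecture}

They proved the case $r=2$ (see also~\cite{Ja19}). For larger $r$, the bound $o(n^{2-1/r})$ was obtained by Conlon, Janzer and Lee~\cite{CJL21} for $C_4$-free $H$ and by Sudakov and Tomon~\cite{ST20} in general.

Power savings for hypercubes and bipartite Kneser graphs were found by Janzer and Sudakov~\cite{JS24}. They used the Cauchy--Schwarz inequality to spread a single coincidence over a whole side of $H$, an idea which also appears in~\cite{KLLT24}. Baek, Conlon and Lee~\cite{BCL25} extended their result to all generalised face-incidence graphs, a class of reflection graphs containing the hypercubes and the incidence graphs of regular polytopes. Definitions are given in Section~\ref{sec:prelim}.

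\begin{theorem}[Baek--Conlon--Lee]\label{thm:BCL}
A generalised face-incidence graph $H$ whose larger part has $t$ vertices satisfies $\ext(n,H)=O(n^{2-c})$ with $c=\frac{v(H)-t-1}{e(H)-t}$.
\end{theorem}

This exponent marks the density at which stars take over, and this limits the theorem in two ways. The first concerns the hypercube $Q_d$, whose extremal number was asked for by Erd\H{o}s~\cite{Er64}. Here Theorem~\ref{thm:BCL} gives the Janzer--Sudakov value $c=(1-2^{1-d})/(d-1)$, which differs from F\"uredi's $1/d$ only in the second-order term. To our knowledge, this was the best bound available for large $d$, while random graphs give the lower bound $\Omega(n^{2-2/d})$. Our main result improves the first-order term. We write $\square$ for the Cartesian product.

\begin{theorem}\label{thm:cube}
For every $d\ge500$,
\[
\ext(n,Q_d)=O\big(n^{2-\frac{11}{10d}}\big).
\]
The same bound holds for $Q_j\,\square\,H_0$, where $j=\lceil d/3\rceil$ and $H_0$ is any bipartite graph with maximum degree at most $d-j$.
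\end{theorem}

The second limitation, pointed out in~\cite{BCL25}, is that Theorem~\ref{thm:BCL} beats F\"uredi's bound only when the two parts of $H$ have nearly the same size. Our next result needs no assumption of this kind.

\begin{theorem}\label{thm:unbalanced}
Let $r\ge2$ and let $H$ be a reflection graph with parts $A$ and $B$. Suppose that the vertices of $B$ have degree $r$ and pairwise distinct neighbourhoods, and that any two vertices of $A$ have fewer than $r$ common neighbours. Then $\ext(n,H)=O(n^{2-1/r-c})$ for some $c>0$.
\end{theorem}

For example, for $1\le a<b<m$, the \emph{$(m,a,b)$-inclusion graph} joins each $a$-subset of $[m]$ to the $b$-subsets containing it. It is an incidence graph of a simplex, and two $a$-sets have at most $\binom{m-a-1}{b-a-1}$ common neighbours. Also, since the faces of a polytope form a lattice, the incidence graph between faces of consecutive dimensions has no $C_4$. This gives the following.

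\begin{corollary}\label{cor:examples}
Conjecture~\ref{conj:CL} holds for every $C_4$-free reflection graph and, in particular, for the incidence graph between the $k$-faces and $(k+1)$-faces of any regular polytope. It also holds for the $(m,a,b)$-inclusion graph whenever $\binom{m-a-1}{b-a-1}<\binom ba$.
\end{corollary}

Thus the conjecture holds for all $(m,a,a+1)$-inclusion graphs. Among those with $a+1\le m/2$, Theorem~\ref{thm:BCL} covers only $a+1=m/2$.

Both proofs use the absence of $H$ as a source of information. It bounds the number of copies of $K_{r,r}$, and so a random tuple of vertices with high entropy cannot have many common neighbours. For Theorem~\ref{thm:unbalanced}, this keeps the stars under control while $H$ is built up by reflections. For Theorem~\ref{thm:cube}, we count homomorphisms not from $Q_d$ but from $Q_j\,\square\,K_{2,d-j}$, which has much smaller average degree. We show that almost all of them are injective and then assemble $Q_d$ from them.

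Section~\ref{sec:prelim} collects the results we quote and proves the entropy inequality. In Section~\ref{sec:proofs}, we first prove Theorem~\ref{thm:unbalanced}, which is the simpler application, and then Theorem~\ref{thm:cube}. We close by describing what remains open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ is a graph on $n$ vertices. We write $\hom(K,G)$ for the number of homomorphisms from $K$ to $G$ and $t(K,G)=\hom(K,G)/n^{v(K)}$. For a tuple $x$ of vertices, not necessarily distinct, $\cod(x)$ is the number of its common neighbours, with $\cod(x)=n$ for the empty tuple.

Unless another base is shown, \emph{logarithms are to base $n$}, and $h$ denotes Shannon entropy in this base. A random vertex therefore has entropy at most $1$. All $o(1)$ terms tend to zero as $n\to\infty$, uniformly over the random variables involved.

\subsection{Reflections and percolation}

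Let $(W,S)$ be a finite Coxeter system, let $I_1,I_2\subseteq S$ and let $W_i$ be the subgroup generated by $I_i$. The associated \emph{reflection graph} has parts $W/W_1$ and $W/W_2$, with an edge between each pair of intersecting cosets. It is a \emph{generalised face-incidence graph} if $|I_1|=|I_2|=|S|-1$.

A \emph{cut involution} of $H$ is an automorphism $\phi$ of order two, together with a partition $V(H)=L\cup F\cup R$, such that $\phi$ fixes $F$ pointwise, $\phi$ exchanges $L$ and $R$, and no edge joins $L$ to $R$. The only property of reflection graphs that we need is the following result of Conlon and Lee~\cite{CL17} (see also~\cite[Section~3.1]{BCL25}).

\begin{theorem}\label{thm:edgeperc}
For every reflection graph $H$, there are edge sets $J_0,\dots,J_m$, with $|J_0|=1$ and $J_m=E(H)$, such that the following holds for each $i<m$. For some cut involution $\phi$ preserving both parts of $H$, the set $J_{i+1}$ consists of the edges of $J_i$ inside $L\cup F$ and their images under $\phi$.
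\end{theorem}

For hypercubes we need two further results. The first is due to Janzer and Sudakov~\cite[Section~2.3]{JS24}. We call the two parts of $Q_j$ \emph{even} and \emph{odd}, and write $M=2^{j-1}$ for their size.

\begin{theorem}\label{thm:strongperc}
Let $j\ge3$, let $P$ be a part of $Q_j$ and let $J_0\subseteq P$ have two elements. Then there are sets $J_1,\dots,J_m=P$ such that, for each $i<m$ and some cut involution $\phi$, the set $J_i$ meets both $L\cup F$ and $R\cup F$ and $J_{i+1}=(J_i\cap(L\cup F))\cup\phi(J_i\cap L)$.
\end{theorem}

The second is Hatami's theorem~\cite{H10} that hypercubes are weakly norming. We write each edge $uv$ of $Q_j$ with its even end first.

\begin{theorem}\label{thm:hatami}
Let $V$ be a finite set and, for $w:V^2\to[0,\infty)$, let $\|w\|^{jM}=\sum_{x}\prod_{uv}w(x_u,x_v)$, where $x$ runs over all maps $V(Q_j)\to V$. Then any non-negative functions $w_{uv}$ satisfy $\sum_x\prod_{uv}w_{uv}(x_u,x_v)\le\prod_{uv}\|w_{uv}\|$.
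\end{theorem}

For $S,T\subseteq V(G)$, let $Q(S,T)$ be the number of homomorphisms $Q_j\to G$ that send the even vertices into $S$ and the odd vertices into $T$. Note that $Q(S,T)=Q(T,S)$. Theorem~\ref{thm:hatami} shows that, for any sets $S_u\subseteq V(G)$,
\begin{equation}\label{eq:holder}
\#\{\text{homomorphisms } x \text{ with } x_u\in S_u\text{ for all }u\}\le\prod_{uv\in E(Q_j)}Q(S_u,S_v)^{1/(jM)}.
\end{equation}
Taking $w_{uv}\equiv1$ outside a subcube, it also shows that
\begin{equation}\label{eq:monotone}
t(Q_j,G)^{1/e(Q_j)}\text{ is non-decreasing in }j\ge1.
\end{equation}

The second part of the next lemma is the Janzer--Sudakov argument, applied to labels of vertices rather than to the vertices themselves.

\begin{lemma}\label{lem:spread}
Let $j\ge3$, let $x$ be a uniformly random homomorphism from $Q_j$ to a graph $\mathcal G$ and let $u,v$ be distinct vertices in a part $P$ of $Q_j$.
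\begin{enumerate}[(i)]
\item If $S\subseteq V(\mathcal G)$, then $\PP(x_u\in S)^M\le\PP(x_w\in S\text{ for all }w\in P)$.
\item There is $D=D(j)$ such that every function $f$ on $V(\mathcal G)$ satisfies
\[
\PP\big(f(x_u)=f(x_v)\big)^D\le\PP(f\circ x\text{ is constant on }P).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is \eqref{eq:holder} with $S_u=S$ and all other sets equal to $V(\mathcal G)$.

For (ii), apply Theorem~\ref{thm:strongperc} to $J_0=\{u,v\}$ and let $p_i$ be the probability that $f\circ x$ is constant on $J_i$. Fix $i$ and the corresponding cut involution $\phi$. Given $x|_F$, the maps $x|_L$ and $(x\circ\phi)|_L$ are independent and identically distributed. Let $\alpha_z$ and $\beta_z$ be the probabilities, given $x|_F$, that $f\circ x$ is identically $z$ on $J_i\cap(L\cup F)$ and on $J_i\cap(R\cup F)$, respectively. Both sets are non-empty, so
\[
p_i=\EE\sum_z\alpha_z\beta_z,\qquad p_{i+1}=\EE\sum_z\alpha_z^2,\qquad \EE\sum_z\beta_z^2\le1.
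\]
By Cauchy--Schwarz, $p_i^2\le p_{i+1}$. Hence $p_0^{2^m}\le p_m$.
\end{proof}

\subsection{Entropy in $H$-free graphs}

We use Shearer's inequality~\cite{CGFS86} in the following form. If $X=(X_i)_{i\in I}$ is a random tuple of vertices and each index lies in at most $\nu$ of the sets $I_1,\dots,I_m\subseteq I$, then
\begin{equation}\label{eq:shearer}
\sum_{l=1}^m\big(|I_l|-h(X_{I_l})\big)\le\nu\big(|I|-h(X)\big).
\end{equation}
This follows from the usual form after adding singletons so that each index is covered exactly $\nu$ times. It remains true when all entropies are conditioned on a further variable.

The next lemma drives both of our proofs. The first half of its proof is a standard dependent random choice argument.

\begin{lemma}\label{lem:key}
Let $H$ be a bipartite graph whose degrees on one side are at most $r$ and let $0\le\beta\le1/r$. Let $G$ be an $H$-free graph with maximum degree $\Delta=O(n^{1-\beta})$. If $X$ is a random tuple of at most $r$ vertices which always has a common neighbour, then
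\[
\EE\log\cod(X)\le1-\frac{h(X)}r+\Big(\frac1r-\beta\Big)+o(1).
\]
\end{lemma}

\begin{proof}
Let $m=v(H)$ and $T=m^2$. We claim that $\hom(K_{r,r},G)\le2(m+1)T^{r-1}n\Delta^r$. Suppose not, and let $(x,y)\in V(G)^r\times V(G)^r$ be a uniformly random homomorphism from $K_{r,r}$. The number of homomorphisms with $\cod(x)<T$ is at most $T^{r-1}\sum_x\cod(x)\le T^{r-1}n\Delta^r$. Thus each of the events $\cod(x)<T$ and $\cod(y)<T$ has probability less than $\frac1{2(m+1)}$.

Let $H$ have parts $A$ and $B$, with degrees at most $r$ in $B$. Map the vertices of $A$ to independent uniform common neighbours of $y$. For each $b\in B$, the image of $N(b)$ is distributed as a subtuple of $x$. When $\cod(y)\ge T$, the map fails to be injective with probability at most $\binom m2/T<1/2$. So, with positive probability, it is injective and the image of every $N(b)$ has at least $T\ge m$ common neighbours. It then extends greedily to a copy of $H$. This contradiction proves the claim.

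Now let $X$ have length $s\le r$. By the claim and H\"older's inequality,
\[
\hom(K_{s,r},G)=\sum_{y\in V(G)^r}\cod(y)^s\le n^{r-s}\hom(K_{r,r},G)^{s/r}=O(n^{r+1-r\beta}).
\]
Adjoining $r$ independent uniform common neighbours to $X$ gives a random homomorphism from $K_{s,r}$ with entropy $h(X)+r\,\EE\log\cod(X)$. This is therefore at most $r+1-r\beta+o(1)$.
\end{proof}

\section{Percolating below the star threshold}\label{sec:proofs}

\subsection{Edge percolation: unbalanced reflection graphs}

We follow the sequence from Theorem~\ref{thm:edgeperc}, realising each reflection by a conditionally independent copy, as in entropy proofs of cases of Sidorenko's conjecture~\cite{CKLL18,Sz15}. The point is to show that the image of $A$ keeps almost full entropy.

\begin{proof}[Proof of Theorem~\ref{thm:unbalanced}]
Fix a small $\e>0$ and suppose that $\ext(n,H)\ge n^{2-1/r-\e}$ for infinitely many $n$. By the Erd\H{o}s--Simonovits regularisation lemma~\cite{ES70,JS12}, there are arbitrarily large $H$-free graphs $G$ with $\Omega(n^{2-1/r-\e})$ edges whose maximum and minimum degrees differ by a bounded factor. By F\"uredi's theorem, their maximum degree is $\Delta=O(n^{1-1/r})$. We take $n$ large in terms of $\e$, so that Lemma~\ref{lem:key} gives
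\begin{equation}\label{eq:light}
\EE\log\cod(X)\le1-h(X)/r+\e
\end{equation}
for every random tuple $X$ of at most $r$ vertices that always has a common neighbour. The constants in the $O(\e)$ terms below grow from step to step but depend only on $H$.

Call $J\subseteq E(H)$ \emph{good} if there is a random $X\in V(G)^A$ such that, for every $b\in B$, the tuple $X_{N_J(b)}$ always has a common neighbour and
\begin{equation}\label{eq:good}
h(X)\ge|A|-O(\e),\qquad \EE\log\cod(X_{N_J(b)})\ge1-\frac{|N_J(b)|}r-O(\e).
\end{equation}
The first inequality implies that $h(X_T)\ge|T|-O(\e)$ for all $T\subseteq A$. A single edge is good, as we may take $X$ to be uniform.

We first check that subsets of a good set $J$ are good. Let $T'\subseteq T=N_J(b)$ and let $Y$ be a uniform common neighbour of $X_T$. Revealing $X_{T'}$, then $Y$ and then the rest of $X_T$, we find that
\[
|T|+1-\frac{|T|}r-O(\e)\le h(X_T,Y)\le|T'|+\EE\log\cod(X_{T'})+|T\setminus T'|\log\Delta.
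\]
Hence $\EE\log\cod(X_{T'})\ge1-|T'|/r-O(\e)$, as required.

Next, let $\phi$ be a cut involution preserving $A$ and $B$, and let $J$ be a good set of edges inside $L\cup F$. We show that $J^+=J\cup\phi(J)$ is good. Write $X_L$ and $X_F$ for the restrictions of $X$ to $A\cap L$ and $A\cap F$. For $b\in B\cap F$, let $f_b$ and $\ell_b$ be the numbers of $J$-neighbours of $b$ in $F$ and in $L$. Its degree in $J^+$ is then $d_b=f_b+2\ell_b\le r$. All sums below are over $b\in B\cap F$.

Given $X$, choose independent uniform common neighbours $Y_b$ of the tuples $X_{N_J(b)}$ and let $Y=(Y_b)_{b\in B\cap F}$. Let $X'$ be a conditionally independent copy of $X_L$ given $(X_F,Y)$, indexed by $A\cap R$ through $\phi$, and set $X^+=(X_L,X_F,X')$. For $b\in B\setminus F$, the tuple $X^+_{N_{J^+}(b)}$ is distributed as $X_{N_J(b)}$ or $X_{N_J(\phi(b))}$, so the conditions on $b$ are inherited. For $b\in B\cap F$, this tuple has the common neighbour $Y_b$.

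By \eqref{eq:good} and \eqref{eq:light}, respectively,
\begin{align*}
h(X_L,X_F,Y)&\ge|A\cap L|+|A\cap F|+\sum_b\Big(1-\frac{f_b+\ell_b}r\Big)-O(\e),\\
h(X_F,Y)&\le|A\cap F|+\sum_b\Big(1-\frac{f_b}r\Big)+O(\e).
\end{align*}
It follows that
\[
h(X^+,Y)=2h(X_L,X_F,Y)-h(X_F,Y)\ge|A|+\sum_b\Big(1-\frac{d_b}r\Big)-O(\e).
\]
Put $\eta=|A|-h(X^+)\ge0$ and $\lambda_b=\EE\log\cod(X^+_{N_{J^+}(b)})-(1-d_b/r)$. Since $h(Y_b\mid X^+)\le\lambda_b+1-d_b/r$, we obtain
\begin{equation}\label{eq:eta}
\eta\le\sum_b\lambda_b+O(\e).
\end{equation}

For a bound in the other direction, let $R_b=N_{J^+}(b)\cap R$ and $\eta_b=\ell_b-h(X'_{R_b}\mid X_L,X_F)\ge0$. The tuple $X^+_{N_{J^+}(b)}$ has entropy at least $d_b-\eta_b-O(\e)$, so \eqref{eq:light} gives $\lambda_b\le\eta_b/r+O(\e)$. If $x\in A\cap R$, then every neighbour of $x$ in $F$ is also a neighbour of $\phi(x)\ne x$. Thus $x$ lies in at most $r-1$ of the sets $R_b$, and \eqref{eq:shearer} yields
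\[
\sum_b\eta_b\le(r-1)\big(|A\cap R|-h(X'\mid X_L,X_F)\big)\le(r-1)\eta.
\]
Substituting into \eqref{eq:eta}, we get $\eta\le(1-1/r)\eta+O(\e)$, so $\eta=O(\e)$. Each $\lambda_b$ is then at most $O(\e)$, and \eqref{eq:eta} shows that each is at least $-O(\e)$. Hence $J^+$ is good.

By Theorem~\ref{thm:edgeperc}, $E(H)$ is good. Let $X$ be the corresponding random tuple. Only $O(n^{|A|-1/r})$ tuples in $V(G)^A$ have two equal entries, two adjacent entries or $r+1$ entries with a common neighbour. If $\e$ is small enough, \eqref{eq:good} shows that $X$ takes some value $x$ with none of these properties. Send each $b\in B$ to a common neighbour of $x_{N(b)}$. No such image is an entry of $x$, since no two entries are adjacent. No two of these images coincide, since $|N(b)\cup N(b')|\ge r+1$ for $b\ne b'$. We have found a copy of $H$, a contradiction.
\end{proof}

\subsection{Strong percolation: the hypercube}

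We now prove Theorem~\ref{thm:cube}. Fix $d\ge500$ and set
\[
j=\lceil d/3\rceil,\qquad k=d-j,\qquad \rho=\frac jd\in\Big[\frac13,\frac25\Big],\qquad \alpha=\frac{11}{10d},\qquad \theta=j\alpha\le0.44.
\]
Let $H=Q_j\,\square\,H_0$, where $H_0$ is bipartite with maximum degree at most $k$. Then $H$ is bipartite with maximum degree at most $d$, and $H_0=Q_k$ gives $H=Q_d$. As before, $M=2^{j-1}$.

We begin with a version of Erd\H{o}s--Simonovits regularisation in which copies of $Q_j$ take the place of edges.

\begin{lemma}\label{lem:reg}
There is $K=K(d)$ such that, for every $C\ge2$, each graph with $n_0$ vertices and at least $Cn_0^{2-\alpha}$ edges has a bipartite subgraph $G$ on $n\ge C^{1/\alpha}$ vertices with the following properties. Here $\Lambda$ and $q$ are defined by $\Lambda=\hom(Q_j,G)=n^{2M}q^{jM}$.
\begin{enumerate}[(i)]
\item $q\ge n^{-\alpha}$ and $G$ has maximum degree at most $Kqn$.
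\item $Q(S,T)\le K\Lambda\mu^{(2-\theta)M}$ whenever $|S|,|T|\le\mu n$.
\item $Q(S,V(G))\le K\Lambda(|S|/n)^{(1-\theta)M}$ for every $S\subseteq V(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Pass to a spanning bipartite subgraph with at least half the edges. By \eqref{eq:monotone}, it receives at least $C^{jM}n_0^{(2-\theta)M}$ homomorphisms from $Q_j$. Among its non-empty induced subgraphs, choose $G_1$ to maximise $\hom(Q_j,G_1)/v(G_1)^{(2-\theta)M}$. Let $V=V(G_1)$, $n=|V|$ and $\Lambda_1=\hom(Q_j,G_1)=n^{2M}q_1^{jM}$. Then $1\ge q_1\ge Cn^{-\alpha}$, so $n\ge C^{1/\alpha}$.

If $|S|,|T|\le\mu n$, then comparing $G_1$ with $G_1[S\cup T]$ shows that, in $G_1$,
\begin{equation}\label{eq:two}
Q(S,T)\le\Lambda_1(2\mu)^{(2-\theta)M}.
\end{equation}
Now suppose $|S|=\mu n>0$ and split $V$ into at most $2/\mu$ sets of size at most $\mu n$. There are at most $(2/\mu)^M$ ways to assign one of these sets to each odd vertex. Applying \eqref{eq:holder} and \eqref{eq:two} to each assignment gives
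\begin{equation}\label{eq:one}
Q(S,V)\le(2/\mu)^M\Lambda_1(2\mu)^{(2-\theta)M}\le\Lambda_1\big(8\mu^{1-\theta}\big)^M.
\end{equation}

By \eqref{eq:monotone}, $G_1$ has average degree at most $q_1n$. So the set $S$ of vertices with degree greater than $K_1q_1n$ has size at most $n/K_1$. By Lemma~\ref{lem:spread}(i) and \eqref{eq:one}, a uniformly random homomorphism from $Q_j$ meets $S$ with probability at most $16MK_1^{\theta-1}$. This is at most $1/2$ for a suitable $K_1=K_1(d)$. Let $G$ be obtained by deleting all edges that meet $S$. Then $\Lambda\ge\Lambda_1/2$ and $q\ge q_1/2$, and all three properties follow.
\end{proof}

Suppose, for a contradiction, that for arbitrarily large $C$ there is an $H$-free graph as in Lemma~\ref{lem:reg}. For the rest of the section, $G$ is the subgraph given by the lemma. It is $H$-free and $n$ may be taken as large as we wish. Put $\gamma=-\log q\in[0,\alpha]$.

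We call homomorphisms $Q_j\to G$ \emph{cubes}, and say that cubes $a$ and $b$ are \emph{adjacent} if $a_ub_u\in E(G)$ for every $u\in V(Q_j)$.

\begin{lemma}\label{lem:cubes}
\begin{enumerate}[(i)]
\item There are at least $\Lambda^2q^{2M}$ ordered pairs of adjacent cubes.
\item Each cube is adjacent to $O(\Lambda q^{(2-\theta)M})$ cubes.
\item For every random cube $b$ and every random variable $\xi$,
\[
h(b\mid\xi)\le\log\Lambda-(1-\theta)\sum_{v\text{ odd}}\big(1-h(b_v\mid\xi)\big)+o(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The number of pairs in (i) is $\hom(Q_{j+1},G)$, which by \eqref{eq:monotone} is at least $n^{4M}q^{2(j+1)M}=\Lambda^2q^{2M}$. Part (ii) follows from \eqref{eq:holder} with $S_u=N(a_u)$ and parts (i) and (ii) of Lemma~\ref{lem:reg}.

In (iii), it is enough to treat constant $\xi$ and then average. For odd $v$, give each $z\in V(G)$ the level
\[
\ell_v(z)=\min\big\{\lfloor-\log_2\PP(b_v=z)\rfloor,\ \lceil\log_2n\rceil\big\}.
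\]
At most $2^{\ell+1}$ vertices have level $\ell$, and $\EE\log2^{\ell_v(b_v)}\le h(b_v)$. The vector $(\ell_v(b_v))_{v\text{ odd}}$ takes $O((\log_2 n)^M)$ values, so its entropy is $o(1)$. By \eqref{eq:holder} and Lemma~\ref{lem:reg}(iii), at most $K\Lambda\prod_v(2^{\ell_v+1}/n)^{1-\theta}$ cubes have a given vector $(\ell_v)$ of levels. Taking logarithms and expectations gives the result.
\end{proof}

Write $\bb=(b^1,\dots,b^k)$ for a $k$-tuple of cubes. We compare three quantities:
\begin{itemize}
\item $Z_1$, the number of tuples $(a,\bb)$ in which $a$ is adjacent to every $b^i$;
\item $Z_2$, the number of tuples $(a,a',\bb)$ in which both $a$ and $a'$ are adjacent to every $b^i$;
\item $Z_*$, the number of tuples counted by $Z_2$ in which $a$ and $a'$ agree on all even vertices.
\end{itemize}
By symmetry, $Z_*$ is unchanged if `even' is replaced by `odd'. Lemma~\ref{lem:cubes}(i) and convexity give
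\begin{equation}\label{eq:lower}
Z_1\ge\Lambda(\Lambda q^{2M})^k\qquad\text{and}\qquad Z_2\ge Z_1^2/\Lambda^k.
\end{equation}

The next proposition is the main step. If $Z_*$ were comparable with $Z_2$, the odd vertices of $a$ would have much freedom when everything else is fixed. By Lemma~\ref{lem:key}, the even vertices would then have low entropy, and this loss turns out to be too great.

\begin{proposition}\label{prop:frozen}
If $n$ is sufficiently large, then $Z_*\le n^{-2}Z_2$.
\end{proposition}

\begin{proof}
For $i\in\{1,2,*\}$, define $z_i$ by $\log Z_i=k\log\Lambda+Mz_i$. Since $\log\Lambda=M(2-j\gamma)$, the inequalities \eqref{eq:lower} say that $z_2\ge2z_1$ and
\[
z_1\ge\sigma:=2-(2-\rho)d\gamma\ge1/6.
\]
Suppose that the proposition fails. Then
\begin{equation}\label{eq:zstar}
z_*\ge2z_1-2/M\ge2\sigma-2/M>0.
\end{equation}

Choose $(a,a',\bb)$ uniformly from the tuples counted by $Z_*$. Let $X$ be the common restriction of $a$ and $a'$ to the even vertices, and let $Y$ and $Y'$ be their restrictions to the odd vertices. For an odd vertex $v$, set
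\[
\tau=\frac{h(X_{N(v)})}j,\qquad
\lambda=\EE\log\cod\big(X_{N(v)},b^1_v,\dots,b^k_v\big),\qquad
\delta=k\big(1-h(b^1_v\mid X,Y,Y')\big).
\]
Translations of $Q_j$ by even vectors preserve the distribution, so none of these depends on $v$.

We first bound $\lambda$ from below. Given $(X,Y,\bb)$, the vertices $Y'_v$ are independent uniform common neighbours of the tuples in the definition of $\lambda$. Hence
\begin{equation}\label{eq:split}
\log Z_*=h(X,Y,\bb)+M\lambda.
\end{equation}
As $h(X,Y,\bb)\le\log Z_1$, this and \eqref{eq:zstar} give
\begin{equation}\label{eq:lamlow}
\lambda\ge z_*-z_1\ge\sigma-2/M.
\end{equation}

Next, we bound $\lambda$ from above. Given $(X,Y,Y')$, the cubes $b^i$ are independent and identically distributed. By Lemma~\ref{lem:cubes}(iii),
\[
\log Z_*=h(X,Y,Y')+k\,h(b^1\mid X,Y,Y')\le3M+k\log\Lambda-(1-\theta)M\delta+o(1).
\]
Since $z_*>0$ and $\theta\le0.44$, it follows that $\delta\le6$ for large $n$. The $d$-tuple in the definition of $\lambda$ has entropy at least
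\[
h(X_{N(v)})+h(b^1_v,\dots,b^k_v\mid X,Y,Y')=j\tau+k-\delta.
\]
Lemma~\ref{lem:key}, with $r=d$ and $\beta=0$, therefore gives
\begin{equation}\label{eq:lamup}
\lambda\le\rho(1-\tau)+7/d+o(1).
\end{equation}

Finally, we bound $z_*$ from above. Each even vertex lies in exactly $j$ of the $M$ sets $N(v)$ with $v$ odd, so \eqref{eq:shearer} gives $h(X)\le M\tau$. Applying Lemma~\ref{lem:key} to each $X_{N(v)}$ gives
\[
h(Y\mid X)\le M(1-\rho\tau+1/d)+o(1),
\]
while Lemma~\ref{lem:cubes}(ii) gives
\[
h(\bb\mid X,Y)\le k\log\Lambda-(2-\theta)Mk\gamma+o(1).
\]
Substituting these three bounds into \eqref{eq:split}, we obtain
\begin{equation}\label{eq:zup}
z_*\le\lambda+1+(1-\rho)\tau-(2-\theta)(1-\rho)d\gamma+1/d+o(1).
\end{equation}

Multiply \eqref{eq:zup} by $\rho$ and use \eqref{eq:lamup} in the form $\rho\tau\le\rho-\lambda+7/d+o(1)$. The result is
\[
\rho z_*+(1-2\rho)\lambda\le\rho(2-\rho)-\rho(1-\rho)(2-\theta)d\gamma+\frac{7-6\rho}d+o(1).
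\]
By \eqref{eq:zstar} and \eqref{eq:lamlow}, the left-hand side is at least $\sigma-2/M$. As $\rho\ge1/3$, we conclude that
\begin{equation}\label{eq:final}
2-\rho(2-\rho)-\big[2-\rho-\rho(1-\rho)(2-\theta)\big]d\gamma\le\frac5d+\frac2M+o(1).
\end{equation}
The term in square brackets is positive, $d\gamma\le1.1$ and $\theta=1.1\rho$. So the left-hand side of \eqref{eq:final} is at least
\[
g(\rho)=-0.2+1.3\rho-2.41\rho^2+1.21\rho^3.
\]
This function is concave on $[1/3,2/5]$, with $g(1/3)>0.0103$ and $g(2/5)>0.0118$. But, since $d\ge500$, the right-hand side of \eqref{eq:final} is less than $0.0101$ for large $n$, a contradiction.
\end{proof}

Percolation now rules out individual coincidences.

\begin{lemma}\label{lem:distinct}
Choose $(a,a',\bb)$ uniformly from the tuples counted by $Z_2$. For all distinct $u,v\in V(Q_j)$, each of the events
\[
a_u=a'_u,\qquad a_u=a_v,\qquad b^1_u=b^2_u,\qquad b^1_u=b^1_v
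\]
has probability $o(1)$.
\end{lemma}

\begin{proof}
Let $\mathcal G$ be the graph on the homomorphisms $K_{2,k}\to G$ in which two are joined if they are adjacent in every coordinate. Then $u\mapsto(a_u,a'_u,b^1_u,\dots,b^k_u)$ is a uniformly random homomorphism $Q_j\to\mathcal G$, so Lemma~\ref{lem:spread} applies. Let $P$ be the part of $Q_j$ containing $u$. Since $G$ is bipartite, the second and fourth events are impossible unless $v\in P$. It therefore suffices to show that each of the following has probability $o(1)$:
\begin{enumerate}[(a)]
\item $a$ and $a'$ agree on $P$;
\item $a$ is constant on $P$;
\item $b^1$ agrees with $b^2$ on $P$ or is constant on $P$.
\end{enumerate}

By Proposition~\ref{prop:frozen}, (a) has probability at most $n^{-2}$. Let $p$ be the probability of (b). Given $\bb$, the cubes $a$ and $a'$ are independent and identically distributed. By Cauchy--Schwarz, they are both constant on $P$, with the same value, with probability at least $p^2/n$. This event implies (a), so $p\le n^{-1/2}$.

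For (c), let $c(a,a')$ be the number of cubes adjacent to both $a$ and $a'$, so that $Z_2=\sum_{a,a'}c(a,a')^k$. Once the other cubes are fixed, at most $2n^{M+1}$ choices of $b^1$ satisfy (c). By H\"older's inequality and \eqref{eq:lower}, the probability of (c) is thus at most
\[
\frac{2n^{M+1}}{Z_2}\sum_{a,a'}c(a,a')^{k-1}\le2n^{M+1}\Big(\frac{\Lambda^2}{Z_2}\Big)^{1/k}\le\frac{2n^{M+1}}{\Lambda q^{4M}}\le2n^{1-M/2},
\]
where the last step uses $(j+4)\gamma\le1/2$.
\end{proof}

It remains to build $H$. We use dependent random choice with cubes in place of vertices, in the resampling form used in~\cite{GJN22,WY26}.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Let $H_0$ have parts $U$ and $U'$. Choose $(a,a')$ according to its distribution in Lemma~\ref{lem:distinct}. Independently and uniformly from the cubes adjacent to both, choose a cube $b^s$ for each $s\in U$, together with $k$ spare cubes. For $t\in U'$, let $\bb(t)$ consist of the cubes $b^s$ with $s\in N(t)$, padded with spare cubes to length $k$. Then, independently for each $t$, choose $a^t$ uniformly from the cubes adjacent to every member of $\bb(t)$. There is at least one such cube, namely $a$.

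The cubes $b^s$ and $a^t$ together form a homomorphism from $Q_j\,\square\,H_0$ to $G$. Each $(a^t,\bb(t))$ has the distribution of $(a,\bb)$ in Lemma~\ref{lem:distinct}, and each $b^s$ has the distribution of $b^1$. So each of these cubes is injective with probability $1-o(1)$.

To separate different cubes, we use the following observation. Suppose that $\xi$ and $\xi'$ are independent and identically distributed given $\omega$, and that $\zeta$ is independent of $\xi$ given $\omega$. Then
\[
\PP(\xi=\zeta)\le\EE\max_z\PP(\xi=z\mid\omega)\le\PP(\xi=\xi')^{1/2}.
\]
Taking $\xi=a^t_u$ and $\omega=\bb(t)$, Lemma~\ref{lem:distinct} shows that $a^t_u$ coincides with a given vertex of another cube in our homomorphism with probability $o(1)$. Taking $\xi=b^s_u$ and $\omega=(a,a')$ shows that $\PP(b^s_u=b^{s'}_v)=o(1)$ whenever $s\ne s'$. By the union bound, the homomorphism is injective with probability $1-o(1)$. This contradicts the assumption that $G$ is $H$-free.
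\end{proof}

\section{Concluding remarks}

Theorem~\ref{thm:cube} does not determine the leading constant in the exponent, which is now known to lie between $11/10$ and $2$. We expect the truth to be $2$ and, more precisely, that
\[
\ext(n,Q_d)=O\big(n^{2-2/(d+2)}\big).
\]
This is the classical bound for $C_4$ when $d=2$ and the bound of Erd\H{o}s and Simonovits~\cite{ES70} when $d=3$. It corresponds to the density at which, in a random graph, a fixed image of the mirror $\{x_1=x_2\}$ is expected to have many extensions to one side. We were unable to prove it.

The constant $11/10$ has not been optimised, but a first-moment calculation suggests that our method cannot pass $4/3$. In a random graph of density $n^{-\alpha}$, the injective tuples should dominate $Z_2$ only if both $(k+j/2)\alpha<1$ and $(j+k/2)\alpha<1$, which forces $\alpha<4/(3d)$.

Conjecture~\ref{conj:CL} also remains open, even for generalised face-incidence graphs. Our proof of Theorem~\ref{thm:unbalanced} needs each vertex of $A\setminus F$ to have fewer than $r$ neighbours in the mirror $F$, since $r$ such neighbours may determine its image. A natural next case is therefore the $(m,1,3)$-inclusion graph with $m\ge5$, that is, the subdivision of the complete $3$-uniform hypergraph.

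\end{document}
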